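\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Wetting and drying in the planar Potts model]
{The critical boundary fields for wetting and drying in the planar
Potts model with $q>4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1980, Abraham computed the boundary field at which a wall of the
planar Ising model becomes completely wet. We solve the corresponding
problem for the $q$-state Potts model on the square lattice, at its
first-order transition, for every $q>4$. Write $\sqrt q=2\cosh\lambda$.
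The ordered and the disordered phase can both be in contact with a wall
carrying a field $h\ge0$ if and only if
\[
\frac{\cosh\frac{5\lambda}2+\cosh3\lambda}{\cosh\frac{3\lambda}2+\cosh3\lambda}
<e^h<
\frac{\cosh\frac{5\lambda}2+\cosh\lambda}{\cosh\frac{3\lambda}2+\cosh\lambda}.
\]
We also compute an order parameter for wetting in closed form, and show
that both transitions are continuous.

The method is adapted from the determination, by Beaton,
Bousquet-M\'elou, de Gier, Duminil-Copin and Guttmann, of the adsorption
point of self-avoiding walks. Weighting loops by their winding gives an
identity with a coefficient that vanishes at the wetting point. A
probabilistic estimate then shows that the bound it provides is sharp.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The $q$-state Potts model on a finite subgraph $\Lambda$ of $\Z^2$ gives
to $\sigma\in\{1,\dots,q\}^\Lambda$ a probability proportional to
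$e^{-\mathcal H(\sigma)}$, where
\[
\mathcal H(\sigma)=-\beta\sum_{x\sim x'}\one[\sigma_x=\sigma_{x'}].
\]
Its phase transition takes place at $e^\beta=1+\sqrt q$~\cite{BD}, and we
keep $\beta$ at this value throughout. For $q>4$ the transition is of
first order~\cite{DGHMT,RS}: $q$ ordered phases coexist with a disordered
one.

When phases coexist, one may ask which of them can touch a wall. Restrict
the model to the half-plane $\Z\times\Z_{\ge0}$, call $\Z\times\{0\}$ the
\emph{wall}, and add to $\mathcal H$ the term $-h\,\one[\sigma_x=1]$ for
each wall site $x$, where $h\ge0$. We call $y=e^h$ the \emph{surface
fugacity}. If $\Lambda$ is a rectangle resting on the wall, let
$\partial\Lambda$ be the union of its other three sides. Leaving the spins
of $\partial\Lambda$ free, or setting them to $1$, and letting $\Lambda$
grow, we obtain two measures $\mu^{\rm f}_h$ and $\mu^1_h$. One speaks of
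\emph{partial wetting} when they differ. If the field is too strong, an
ordered layer of diverging thickness keeps the disordered phase away from
the wall. This is \emph{complete wetting}. If it is too weak, the roles of
the phases are exchanged, and one speaks of \emph{drying}, or of
surface-induced disorder~\cite{Lip}.

For the low-temperature planar Ising model, Abraham~\cite{Abr} located the
wetting transition exactly. Fr\"ohlich and Pfister~\cite{FP} related it to
the uniqueness of half-space Gibbs measures, which is the point of view
taken here. Abraham's calculation relies on free fermions, and these are
not available for $q>4$.

For the Potts model, boundary effects have been studied when $q$ is large,
by Borgs, Koteck\'y and Medve\v d~\cite{BKM} and by Dobrovolny, Laanait and
Ruiz~\cite{DLR}. For all $q>4$, Glazman and Manolescu~\cite{GM} showed that
there is no percolation in a half-plane with a free wall. This settles the
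case $h=0$ and, by duality, the case $e^h\ge1+\sqrt q$. More recently,
Dober, Glazman and Ott described the order--disorder interface in the
bulk~\cite{DGO1}, and the disordered layer between two ordered
phases~\cite{DGO2}. In the physics literature, the Bethe ansatz and vertex
operators give critical boundary fields for the related XXZ
chain~\cite{JKKKM,KS}. To our knowledge, the transition points of the Potts
wall had not been determined for any $q>4$.

Write $\sqrt q=2\cosh\lambda$ with $\lambda>0$. For $1\le r\le\infty$, set
\begin{equation}\label{eq:Y}
Y(r)=\frac{\cosh(5\lambda/2)+\cosh(r\lambda)}{\cosh(3\lambda/2)+\cosh(r\lambda)},
\qquad
\alpha(r)=\frac{1-e^{-2(r-1)\lambda}}{1-e^{-2r\lambda}} .
\end{equation}
As $r$ grows, $Y$ decreases to $Y(\infty)=1$, while $\alpha$ increases from
$0$ to $1$. Let
\[
y_-=Y(3),\qquad y_+=Y(1).
\]

\begin{Theorem}\label{thm:potts}
Let $q\ge5$ be an integer and $h\ge0$. Then $\mu^{\rm f}_h\ne\mu^1_h$ if
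and only if $y_-<e^h<y_+$.
\end{Theorem}

For $q=5$, for instance, $y_-\approx1.155$ and $y_+\approx1.227$.

We prove a finer statement for the random-cluster model, in which $q>4$ is
any real number. A configuration is a pair $(\omega,\eta)$, where $\omega$
is a set of \emph{open} edges of $\Lambda$ and $\eta$ is a set of
\emph{marked} wall sites. A cluster of $\omega$ is \emph{marked} if it
meets $\eta$, and \emph{exposed} if it meets $\partial\Lambda$. For
$y\ge1$, the free measure is
\[
\phi^0_{\Lambda,y}(\omega,\eta)\ \propto\
\sqrt q^{\,|\omega|}\,(y-1)^{|\eta|}\,q^{\#\{\text{unmarked clusters}\}} .
\]
In the wired measure $\phi^1_{\Lambda,y}$, only the clusters that are
neither marked nor exposed receive a factor $q$. The half-plane limits are
denoted by $\phi^0_y$ and $\phi^1_y$.

We write $i$ for the wall site $(i,0)$, and $e_i$ for the edge from $i$ to
$i+1$. A cluster \emph{covers} $e_i$ if it contains a marked site on each
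side of the midpoint of $e_i$. Our two order parameters are
\[
U(y)=\phi^0_y(\text{no cluster covers }e_0),\qquad
\theta(y)=\phi^1_y(0\leftrightarrow\infty).
\]

\begin{Theorem}\label{thm:main}
Let $q>4$ and $y\ge1$.
\begin{itemize}
\item[(i)] There is an infinite cluster under $\phi^0_y$ if and only if
$y\ge y_+$, and under $\phi^1_y$ if and only if $y>y_-$. The two measures
differ if and only if $y_-<y<y_+$.
\item[(ii)] For $1\le r\le\infty$ we have $U(Y(r))=\alpha(r)$.
\item[(iii)] For $2<r\le3$ we have
$\theta(Y(r))\le\dfrac{\alpha(3)-\alpha(r)}{1-\alpha(r)}$.
\end{itemize}
\end{Theorem}

Thus $U$ vanishes linearly at $y_+$, and $\theta(y)=O(y-y_-)$ at $y_-$.

Our strategy comes from the work of Beaton, Bousquet-M\'elou, de Gier,
Duminil-Copin and Guttmann~\cite{BBDDG} on adsorbing self-avoiding walks.
They start from a local identity between walks weighted by their winding,
and note that a surface fugacity disturbs it only on the surface, in a way
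that can be computed. The resulting global identity has a coefficient that
vanishes at an explicit fugacity. Positivity gives one bound on the
critical point, and the decay of a remainder gives the other.

In Section~\ref{sec:identity} we carry out the first step for the loops of
the random-cluster model. The parafermionic relation of~\cite{BBDDG} is
replaced by the invariance of the winding weights of Baxter, Kelland and
Wu~\cite{BKW} under $\lambda\mapsto-\lambda$. This symmetry was exploited,
without a field, by Glazman and Peled~\cite{GP} and by Ray and
Spinka~\cite{RS}. The field is encoded by a matrix of rank one, as in the
blob algebra of Martin and Saleur~\cite{MS}. We obtain two global
identities, with coefficients $\alpha(r)$ and $1/\alpha(3)$.
Section~\ref{sec:confined} collects estimates on clusters in a half-plane
and in long rectangles. The theorems are proved in
Section~\ref{sec:proof}, except for the estimate on the remainder, which is
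left to the appendix.

\section{Winding weights in the presence of a boundary field}
\label{sec:identity}

We use the notation
\[
t=e^\lambda,\qquad n=\sqrt q=t+t^{-1},\qquad S(x)=\sinh(\lambda x),\qquad
b_r(x)=\frac{S(r-x)}{S(r)},
\]
with $b_\infty(x)=t^{-x}$. Note that $\alpha(r)=t\,b_r(1)$. Matrices are
indexed by the signs $+1,-1$, in this order. We set $D=\diag(t,t^{-1})$,
and let $J$ be the matrix that exchanges the two signs. In this section we
fix a rectangle $\Lambda$ resting on the wall and one of its wall edges
$e_i$.

A \emph{corner} is a vertex of $\Lambda$ together with an incident face of
$\Z^2$. We draw it as an edge of the medial lattice, directed anticlockwise
around the vertex. A configuration $\omega$ links the corners into loops.
Consider the corner of $v$ that arrives at the edge $e=vv'$. If $e$ is
open, the loop turns right by $\pi/2$, to the corner of $v'$ that leaves
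$e$. Otherwise it turns left by $\pi/2$, to the next corner of $v$. Each
cluster has one outer loop, of winding $2\pi$, and one loop of winding
$-2\pi$ around each of its holes. By Euler's formula, $n^{\#\text{loops}}$
is proportional to $n^{|\omega|}q^{\#\text{clusters}}$.

A turn made at an edge that does not belong to $\Lambda$ is called a
\emph{contact}. There is one \emph{wall contact} below each wall site, and
the other contacts are at vertices of $\partial\Lambda$. All contacts of a
cluster $C$ lie on its outer loop. We denote by $m(C)$ the number of its
wall contacts, and by $2\kappa(C)$ the number of its other contacts. So $C$
is exposed if and only if $\kappa(C)>0$.

Now let $s$ assign a sign to each corner. Given a matrix $M$ and a matrix
$N\in\{I,D^{-1/2}\}$, we define $W_{M,N}(s)$ as the product of the
following factors.
\begin{itemize}
\item An edge $vv'$ of $\Lambda$, with signs $a,a'$ on the arriving corners
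of $v,v'$ and signs $d,d'$ on their leaving corners, contributes
\begin{equation}\label{eq:edge}
t^{(a+a')/4}\,\one[d=a,\ d'=a']+t^{-(a+a')/4}\,\one[d=a',\ d'=a].
\end{equation}
The first term stands for a closed edge, the second for an open one.
\item A contact with arriving sign $a$ and leaving sign $d$ contributes the
$(a,d)$ entry of $D^{1/8}MD^{1/8}$ if it is a wall contact, and of
$D^{1/4}N$ otherwise.
\end{itemize}
Thus, apart from the matrices $M$ and $N$, a piece of loop of winding
$2\pi x$ carries the matrix $D^x$.

Let $\Phi(s)$ be the sum of the signs of the corners that cross the
vertical line of abscissa $i+\frac14$ from left to right, minus the sum of
the signs of those that cross it from right to left. Our observable is
\[
Z_\tau(M,N)=\sum_s t^{\tau\Phi(s)}\,W_{M,N}(s),\qquad \tau\in\{-1,0,1\}.
\]

\begin{Lemma}[\textbf{The local identity}]\label{lem:local}
For a matrix $M$, let $\widehat M=D^{-1/4}JMJD^{-1/4}$. This involution
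exchanges $I$ and $D^{-1/2}$, and
\[
W_{M,N}(s)=W_{\widehat M,\widehat N}(-s).
\]
In particular, $Z_\tau(M,N)=Z_{-\tau}(\widehat M,\widehat N)$.
\end{Lemma}

\begin{proof}
The factor~\eqref{eq:edge} equals $t^{1/2}+t^{-1/2}$ if the four signs
agree. It equals $1$ if $a+a'=d+d'=0$, and it vanishes otherwise. So it is
unchanged when all signs are reversed. At a contact, reversing the signs
conjugates the matrix by $J$. Since $JDJ=D^{-1}$, we have
$JD^{1/8}MD^{1/8}J=D^{1/8}\widehat MD^{1/8}$, and likewise for $N$.
\end{proof}

To interpret $Z_\tau$, we introduce two families of probability measures.
For $1<r\le\infty$ and $y\ge1$, let
\begin{equation}\label{eq:P}
\PP_{r,y}(\omega,\eta)\ \propto\ n^{|\omega|}(y-1)^{|\eta|}\prod_C w(C),
\end{equation}
where
\[
w(C)=\begin{cases}
2n\cosh\big((1-\kappa(C))\lambda\big)&\text{if $C$ is unmarked},\\
n\,b_r(1-\kappa(C))&\text{if $C$ is marked}.
\end{cases}
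\]
These weights are positive because $r>1$. Let $\FF_{r,y}$ be defined in the
same way, with $\kappa(C)$ replaced by $0$. Since $n\,b_2(1)=1$, we have
$\FF_{2,y}=\phi^0_{\Lambda,y}$. Expectations are written with square
brackets.

We say that $M$ has \emph{type} $(r,y)$ if it is a positive multiple of
$I+(y-1)\Pi$, where $\Pi$ has rank one and $\Tr(\Pi D^x)=b_r(x)$ for all
real $x$.

\begin{Lemma}\label{lem:loops}
If $M$ has type $(r,y)$, then
\[
\frac{Z_\tau(M,D^{-1/2})}{Z_0(M,D^{-1/2})}=
\PP_{r,y}\Bigg[\prod_{C\text{ covers }e_i}
\frac{b_r(\tau)\,b_r(1-\tau-\kappa(C))}{b_r(1-\kappa(C))}\Bigg].
\]
The same holds for $Z_\tau(M,I)/Z_0(M,I)$, with $\FF_{r,y}$ in place of
$\PP_{r,y}$ and $0$ in place of $\kappa(C)$.
\end{Lemma}

\begin{proof}
Choosing one term of~\eqref{eq:edge} at each edge amounts to choosing
$\omega$. The sum over $s$ is then a product of traces, one for each loop.
A loop around a hole contributes $\Tr D^{-1}=n$.

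Consider the outer loop of a cluster with $m_1$ wall sites to the left of
the midpoint of $e_i$ and $m_2$ to the right. It visits its wall contacts
from left to right, and heads east in the middle of each of them. Since it
is a simple curve lying above these contacts, its winding between two
consecutive ones is $0$. The arc that returns from the last to the first
has winding $2\pi$, and carries all the other contacts. An arc that crosses
the line of abscissa $i+\frac14$ a net $k$ times gains a factor
$D^{k\tau}$. So the loop contributes
\[
\Tr\big(M^{m_1}D^{\tau}M^{m_2}D^{1-\tau}N^{2\kappa}\big),
\]
and this remains true if $m_1$ or $m_2$ is zero.

Take $N=D^{-1/2}$. We may assume $M=I+(y-1)\Pi$. Expand, and let $\eta$ be
the set of sites where $\Pi$ is chosen. As $\Pi$ has rank one,
$\Pi D^x\Pi=b_r(x)\Pi$, and in particular $\Pi^2=\Pi$. Apart from the
powers of $y-1$, the trace is $2\cosh((1-\kappa)\lambda)$ for an unmarked
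cluster. It is $b_r(\tau)b_r(1-\tau-\kappa)$ for a cluster that covers
$e_i$, and $b_r(1-\kappa)$ for any other marked cluster. Euler's formula
concludes the proof. The case $N=I$ is identical.
\end{proof}

The next lemma computes the effect of the local identity on the wall. It is
the origin of the function $Y$.

\begin{Lemma}\label{lem:wall}
Let $y=Y(r)$ with $1<r\le\infty$. There is a matrix $M$ of type $(2,y)$
such that $\widehat M$ has type $(r,\hat y)$ for some $\hat y>1$.
\end{Lemma}

\begin{proof}
Let $\delta=(y-1)/(2S(2))$ and
\[
M=I+\delta\begin{pmatrix}-t^{-2}&1\\-1&t^2\end{pmatrix},
\quad\text{so that}\quad
\widehat M=\begin{pmatrix}t^{-1/2}+\delta t^{3/2}&-\delta\\
\delta&t^{1/2}-\delta t^{-3/2}\end{pmatrix}.
\]
The matrix $M$ has type $(2,y)$. For $r<\infty$, the equation $y=Y(r)$
reads
\[
\delta\big(\cosh(r\lambda)+\cosh(3\lambda/2)\big)=\sinh(\lambda/2).
\]
It says that the second diagonal entry of $\widehat M$ exceeds the first by
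$2\delta\cosh(r\lambda)$. Hence
\[
\widehat M=\rho I+\delta\begin{pmatrix}-t^{-r}&-1\\1&t^r\end{pmatrix},
\qquad \rho=t^{-1/2}+\delta t^{3/2}+\delta t^{-r}>0,
\]
which has type $(r,\hat y)$ with $\hat y=1+2\delta S(r)/\rho$. For
$r=\infty$ we have $M=I$, and $\widehat M=t^{-1/2}\diag(1,t)$ has type
$(\infty,t)$.
\end{proof}

If two clusters cover $e_i$, then one of them separates the other from
$\partial\Lambda$. So at most one exposed cluster covers $e_i$. Let
$\kappa_i$ be its value of $\kappa$, with $\kappa_i=0$ if there is no such
cluster. Let $V_i$ be the event that no unexposed cluster covers $e_i$.

\begin{Proposition}[\textbf{The global identities}]\label{prop:global}
Let $y=Y(r)$ with $1<r<\infty$. Then
\begin{equation}\label{eq:A}
\phi^0_{\Lambda,y}(e_i\text{ is uncovered})
=\alpha(r)\;\PP_{r,\hat y}\bigg[\frac{S(r+\kappa_i)}{t\,S(r-1+\kappa_i)}\bigg]
\end{equation}
and
\begin{equation}\label{eq:B}
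\PP_{2,y}(e_i\text{ is uncovered})
+\frac1{\alpha(3)}\;\PP_{2,y}\bigg[\frac{t\,S(\kappa_i)}{S(1+\kappa_i)}\,
\one_{V_i}\bigg]=1 .
\end{equation}
\end{Proposition}

\begin{proof}
Take $M$ as in Lemma~\ref{lem:wall}. By Lemma~\ref{lem:local},
\[
\frac{Z_{-1}(M,N)}{Z_0(M,N)}=
\frac{Z_{1}(\widehat M,\widehat N)}{Z_0(\widehat M,\widehat N)} .
\]
We evaluate both sides with Lemma~\ref{lem:loops}. The factor of a covering
cluster is
\[
\frac{S(3)}{S(2)}\,\frac{S(\kappa)}{S(1+\kappa)}\ \text{ on the left},
\qquad
\frac{S(r-1)}{S(r)}\,\frac{S(r+\kappa)}{S(r-1+\kappa)}\ \text{ on the right}.
\]
At $\kappa=0$ these are $0$ and $1$ respectively. The choice $N=I$
gives~\eqref{eq:A}, and $N=D^{-1/2}$ gives~\eqref{eq:B}.
\end{proof}

As $\kappa_i\to\infty$, the fraction under the expectation decreases to $1$
in~\eqref{eq:A}, and increases to $1$ in~\eqref{eq:B}. The coefficient
$\alpha(r)$ vanishes at $r=1$, which signals the wetting transition. Drying
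will occur where it equals $\alpha(3)$.

\section{Confined clusters}\label{sec:confined}

A mark may be viewed as an open edge to an extra vertex below the wall.
Then $\phi^0_{\Lambda,y}$ and $\phi^1_{\Lambda,y}$ are ordinary
random-cluster measures on a planar graph, and we use their standard
properties freely~\cite[Chapters 3 and 4]{Gri}. These are the FKG
inequality, the domain Markov property, finite energy, and monotonicity in
$y$, in the domain and in the boundary condition. They imply that
$\phi^0_y\le\phi^1_y$ exist, and are invariant and ergodic under horizontal
translations.

We denote by $C_x$ the cluster of $x$, and by $B_\ell(x)$ the box of radius
$\ell$ around $x$, cut off by the wall if necessary. Diameters refer to the
supremum norm. Let $\psi^0$ and $\psi^1$ be the critical free and wired
measures on $\Z^2$, which are dual to each other. We need two further
results from the literature. The first one is the exponential decay proved
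for $q>4$ in~\cite{DGHMT}: there are $c,K>0$ such that
\begin{equation}\label{eq:decay}
\psi^0(\diam C_0\ge d)\le Ke^{-2cd}\qquad\text{for all }d .
\end{equation}
The second is recalled in Section~\ref{sec:exchange}. From now on $c$ is
fixed, while $K$ denotes constants that may change from line to line and do
not depend on the domain.

\subsection{Clusters in a half-plane}

The event that $e_0$ is covered is an increasing union of increasing local
events. Hence
\begin{equation}\label{eq:U}
\phi^0_{B_\ell(0),y}(e_0\text{ is covered})\nearrow1-U(y)
\qquad\text{as }\ell\to\infty,
\end{equation}
and $U$ is non-increasing. The next two lemmas show that $U$ detects
complete wetting.

\begin{Lemma}\label{lem:tight}
If $U(y)>0$, then $\sup_x\phi^0_y(\diam C_x\ge j)\to0$ as $j\to\infty$.
\end{Lemma}

\begin{proof}
A cluster with infinitely many wall sites has infinitely many marks, by
finite energy, and so it covers a half-line. By ergodicity, there are
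almost surely uncovered edges on every half-line. Thus $m(C_0)<\infty$
almost surely.

Under $\phi^0_{\Lambda,y}$, the law of $\omega$ is $\phi^0_{\Lambda,1}$
tilted by
\[
G^0(\omega)=\prod_C\Big(1+\frac{y^{m(C)}-1}q\Big).
\]
The logarithm of each factor is a convex function of $m(C)$ that vanishes
at $0$, so $G^0$ is increasing. Under $\phi^0_{\Lambda,1}$, given $C_x=C$,
the rest of the configuration has the free law on $\Lambda\setminus C$.
Therefore
$\phi^0_{\Lambda,1}[G^0\mid C_x=C]\le y^{m(C)}\phi^0_{\Lambda,1}[G^0]$,
that is,
\[
\phi^0_{\Lambda,y}(C_x=C)\le y^{m(C)}\,\phi^0_{\Lambda,1}(C_x=C).
\]
Fix $\eps>0$ with $y^\eps\le e^c$. By~\eqref{eq:decay}, the probability
that $\diam C_x\ge j$ and $m(C_x)\le\eps\diam C_x$ is at most $Ke^{-cj}$.

Any other cluster $C$ of diameter at least $j\ge1$ has $m(C)>\eps j$. It
has at most $\diam C+1\le2m(C)/\eps$ vertices in each row. Averaging along
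the row of $x$ and letting $\Lambda$ grow, we get
\[
\phi^0_y(\diam C_x\ge j)\le Ke^{-cj}+\frac2\eps\,\phi^0_y\big(m(C_0)>\eps j\big).
\]
The right-hand side does not depend on $x$ and tends to $0$.
\end{proof}

\begin{Lemma}\label{lem:unique}
If $U(y)=0$ or $\theta(y)=0$, then $\phi^0_y=\phi^1_y$.
\end{Lemma}

\begin{proof}
Let $U(y)=0$ and fix $\ell$. By finite energy, $e_0$ is $\phi^0_y$-almost
surely still covered after we erase the marks in $B_\ell(0)$ and close the
edges incident to it. So this box is surrounded by an open path joining two
marks, that is, by a circuit through the extra vertex. For $\Lambda$ large,
such a circuit exists with $\phi^0_{\Lambda,y}$-probability close to $1$.
Inside the outermost one the law is wired, and dominates $\phi^1_y$. Hence
$\phi^0_y\ge\phi^1_y$.

If $\theta(y)=0$, then by finite energy $\phi^1_y$ has no infinite cluster.
The exposed clusters of $\phi^1_{\Lambda,y}$ thus avoid $B_\ell(0)$ with
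probability tending to $1$. On their complement the law is free, so
$\phi^1_y\le\phi^0_y$.
\end{proof}

\subsection{Clusters in a long rectangle}\label{sec:rect}

From now on, $\PP_{r,y}$ and $\FF_{r,y}$ are considered on
\[
\Lambda=\{0,\dots,L\}\times\{0,\dots,T\},\qquad L=T^2,
\]
where $T$ tends to infinity through perfect squares. We write
$\langle x_i\rangle=\frac1L\sum_{i=0}^{L-1}x_i$ for averages along the
wall.

The sum of the $\kappa(C)$ over all clusters depends only on $\Lambda$. So
in~\eqref{eq:P} we may replace $w(C)$ by $t^{-\kappa(C)}w(C)$. This new
weight lies between two positive constants, and equals $q$ if $C$ meets
neither the wall nor $\partial\Lambda$. Consequently $\PP_{r,y}$ has finite
energy, uniformly in $T$ (for the marks, provided $y>1$). Moreover, the law
of $\omega$ has density at most $K^L$ with respect to
$\phi^0_{\Lambda,1}$.

For a finite set $A$ of vertices, let $\Delta_d(A)$ be the sum of the
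diameters of the clusters that meet $A$ and have diameter at least $d$. For
$1\le R\le T$, let $\Xi_R$ be the number of clusters of the restriction of
$\omega$ to the rows $0,\dots,R$ that join row $0$ to row $R$.

\begin{Lemma}\label{lem:few}
If $\psi$ is $\psi^0$, or the critical free measure on a finite subgraph of
$\Z^2$, then
\[
\psi\big[e^{c\Delta_d(A)}\big]\le(1+Ke^{-cd})^{|A|}.
\]
Moreover $\PP_{r,y}[\Xi_R]\le KL/R$. In particular, the expected number of
exposed clusters that meet the wall is $o(L)$.
\end{Lemma}

\begin{proof}
Reveal the clusters of the vertices of $A$ one after the other. Given the
previous ones, each new cluster has a free law, so its diameter
satisfies~\eqref{eq:decay}. This gives the first bound.

Under $\PP_{r,y}$, the restriction of $\omega$ to the rows $0,\dots,R$ has
density at most $K^L$ with respect to the free measure on these rows.
Indeed, a change of boundary condition on row $R$ costs a factor at most
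$q^{L+1}$. Apply the first bound with $A$ the row $0$ and $d=R$. We get
$\PP_{r,y}(R\,\Xi_R\ge u)\le K^Le^{-cu}$ for all $u$, and hence the second
bound. Finally, at most $\Xi_T+2T+2$ exposed clusters meet the wall.
\end{proof}

For $0\le a<R$, consider the dual-open paths that cross the rows
$a,\dots,R$ from bottom to top. Let $X_{a,R}$ be the number of edges of row
$a$ at which such a path starts. Opening these edges creates an open
left--right crossing of $\Lambda$ within these rows. Given a sequence of
values of $T$, we say that \emph{the bottom is sealed} for $\PP_{r,y}$ if
\[
\inf_{a<R}\ \limsup_{T}\ \frac1L\,\PP_{r,y}[X_{a,R}]=0 .
\]
We say that \emph{the top is sealed} if the same holds with the rows
numbered from the top.

On the event $X_{a,R}\le\eps L$, opening these edges multiplies the
probability by at least $K^{-\eps L}$. The operation is at most
$\sum_{j\le\eps L}\binom Lj$-to-one. So for every event $E$ that is
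preserved when edges of row $a$ are opened,
\begin{equation}\label{eq:surgery}
\PP_{r,y}(E,\ X_{a,R}\le\eps L)\le
e^{\gamma(\eps)L}\,\PP_{r,y}(E,\ \text{the rows $a,\dots,R$ are crossed}),
\end{equation}
where $\gamma(\eps)\to0$ as $\eps\to0$, and $\gamma$ does not depend on $a$
or $R$. This is a simple form of the minimal section argument used in the
Wulff construction~\cite{Bod}.

\subsection{The local identity exchanges order and disorder}
\label{sec:exchange}

Given the signs, the two terms of~\eqref{eq:edge} define a rule for drawing
the edges independently. If the four signs around an edge are not all
equal, its state is forced. If they all equal $a$, it is closed with
probability $t^{a/2}/(t^{1/2}+t^{-1/2})$. Applying this rule to $-s$ gives
the \emph{reversed rule}, in which the forced edges are the same and the
two probabilities are exchanged.

Under $\psi^0$ all loops are finite. Give them independent signs, equal to
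$+1$ with probability $t/n$ for an outer loop and $t^{-1}/n$ for a loop
around a hole. Given the resulting field $s$, the configuration $\omega$
follows the above rule, as one sees by taking a limit from finite volume.
We use the following result of Glazman and Peled~\cite[Theorem~2 and its
proof]{GP}.
\begin{quote}
\emph{For $q>4$, the field $s$ is the gradient of the flat Gibbs state
$\mathsf{HF}^{0,1}$ of the six-vertex model. Its law is invariant under a
reflection of the plane that exchanges the vertices and the faces of
$\Z^2$.}
\end{quote}
This reflection exchanges open and dual-open edges, and so turns the rule
into the reversed rule. It follows that \emph{the reversed rule, applied to
$s$, gives a sample of $\psi^1$}.

\begin{Proposition}\label{prop:exchange}
Let $y=Y(r)$ with $1<r\le\infty$, and let $(\FF,\PP)$ be either
$(\FF_{2,y},\PP_{r,\hat y})$ or $(\FF_{r,\hat y},\PP_{2,y})$. Assume that,
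for every $\ell$,
\begin{equation}\label{eq:hyp}
\lim_{a\to\infty}\limsup_{T\to\infty}\,
\big\langle\FF(B_\ell(x_i)\leftrightarrow\text{wall})\big\rangle=0,
\end{equation}
where $x_i=(i,a)$. Then the bottom is sealed for $\PP$. If~\eqref{eq:hyp}
holds with $x_i=(i,T-a)$, then the top is sealed for $\PP$.
\end{Proposition}

\begin{proof}
Let $E$ be an event that depends on the edges of a box of radius $k$, and
let $E_i$ be its translate to $B_k(x_i)$. Let $f(s)\in[0,1]$ be the
probability of $E_i$ under the reversed rule. It depends only on the signs
in $B_k(x_i)$. Let $M$ be the matrix associated with $\FF$ by
Lemma~\ref{lem:wall}. Lemma~\ref{lem:local} gives
\[
\PP(E_i)=\frac1{Z_0(M,I)}\sum_sW_{M,I}(s)f(s).
\]
Expanding as in Lemma~\ref{lem:loops}, we can write this as
$\FF[\bar f(\omega,\eta)]$. Here $\bar f$ is the integral of $f$ against a
signed product measure. Unmarked loops receive independent signs, with the
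probabilities given above. Since $\Pi$ has rank one, the weight of a marked
loop factorises over its arcs between consecutive marks. Such an arc has
sign $u$ with weight $\Pi_{uu}$, or $t^u\Pi_{uu}/\Tr(\Pi D)$ if it is the
returning arc. In each case the two weights sum to $1$. A bounded number of
arcs visit $B_k(x_i)$, so $|\bar f|$ is bounded by a constant depending on
$k$ but not on $T$, $a$ or $i$.

Under $\FF$, given the clusters that meet the wall, the remaining edges
have the critical free law. By~\eqref{eq:hyp} and monotonicity in the
domain, the averaged law of $\omega$ around $x_i$ tends to $\psi^0$ as
$T\to\infty$ and then $a\to\infty$. All loops are finite under $\psi^0$ and
$\bar f$ is bounded. Hence $\langle\PP(E_i)\rangle\to\psi^1(E)$ in the same
limit.

Take for $E$ the event that a dual-open path joins the horizontal edge at
the centre of the box to the boundary of the box. Then
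$X_{a,a+k}\le\sum_i\one_{E_i}+2k$, where the sum is over the boxes
contained in $\Lambda$. By~\eqref{eq:decay} and duality, $\psi^1(E)\to0$ as
$k\to\infty$.
\end{proof}

\section{The critical fugacities are $y_-$ and $y_+$}\label{sec:proof}

\subsection{A lower bound on the wetting point}\label{sec:lower}

Let $y=Y(r)$ with $1<r<\infty$. The expectation in~\eqref{eq:A} is at least
$1$. By~\eqref{eq:U},
\[
U(y)\ge\alpha(r)>0 .
\]
Also $U(1)=1$. Thus Lemma~\ref{lem:tight} applies for all $y<y_+$, and
$\phi^0_y$ has no infinite cluster.

\subsection{Divergence of $\kappa_i$}

To show that this bound is sharp, we need $\kappa_i$ to be large. The
following result plays the part of the decay of bridges in~\cite{BBDDG}. It
is proved in the appendix.

\begin{Theorem}\label{thm:kappa}
Let $1<r<\infty$ and $y>1$. Assume that, along a sequence of values of $T$,
the top and the bottom are sealed for $\PP_{r,y}$. Then, along this
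sequence, $\langle\PP_{r,y}(\kappa_i\ge k)\rangle\to1$ for every $k$.
\end{Theorem}

\subsection{An upper bound on the wetting point}\label{sec:upper}

Let again $y=Y(r)$ with $1<r<\infty$. Since $\FF_{2,y}\le\phi^0_y$,
Lemma~\ref{lem:tight} gives~\eqref{eq:hyp} for both choices of $x_i$. By
Proposition~\ref{prop:exchange}, Theorem~\ref{thm:kappa} applies to
$\PP_{r,\hat y}$. Average~\eqref{eq:A} over $i$ and let $T\to\infty$. The
left-hand side tends to $U(y)$, by~\eqref{eq:U}. The fraction on the right
is bounded and tends to $1$ in probability. Therefore
\[
U(Y(r))=\alpha(r).
\]
Let $r$ decrease to $1$. As $U$ is non-increasing, it vanishes on
$[y_+,\infty)$. This proves Theorem~\ref{thm:main}(ii), and
Lemma~\ref{lem:unique} gives
\begin{equation}\label{eq:wet}
\phi^0_y=\phi^1_y\qquad\text{for }y\ge y_+ .
\end{equation}

\subsection{The limit of $\PP_{2,y}$}

Before we can use~\eqref{eq:B}, we must compare $\PP_{2,y}$ with the wired
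measure.

\begin{Lemma}\label{lem:top}
For $1\le y\le Y(2)$, the top is sealed for $\PP_{2,y}$.
\end{Lemma}

\begin{proof}
We have
\[
y_+-1=n\,\frac{\cosh(3\lambda/2)-\cosh(\lambda/2)}
{\cosh(3\lambda/2)+\cosh\lambda}<n,
\]
so $\phi^0_{1+n}=\phi^1_{1+n}$ by~\eqref{eq:wet}. The planar duals of these
measures are $\phi^1_1$ and $\phi^0_1$. Thus $\phi^1_1=\phi^0_1$ has no
infinite cluster, as was shown in~\cite{GM}.

Write $y=Y(r)$ with $r\ge2$. Under $\FF_{r,\hat y}$, a marked cluster has
weight $n\,b_r(1)\ge1$. Consider a box of radius $T/2$ centred on the top
row. By Holley's criterion, the restriction of $\FF_{r,\hat y}$ to it is
dominated by the measure that is free along the top row and wired on the
other three sides. As $T\to\infty$, the latter tends to a reflection of
$\phi^1_1$. So~\eqref{eq:hyp} holds for $\FF_{r,\hat y}$ with
$x_i=(i,T-a)$, and Proposition~\ref{prop:exchange} applies.
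\end{proof}

Translate a sample of $\PP_{2,y}$ so that a uniformly chosen wall site is
at the origin. A weak limit $\nu$ of this law, along a sequence of values
of $T$, is called an \emph{averaged limit}. It is invariant under
horizontal translations.

Under $\PP_{2,y}$ or $\phi^1_{\Lambda,y}$, given the exposed clusters, the
configuration on their complement $\Lambda'$ has law
$\phi^0_{\Lambda',y}\le\phi^0_y$. For $y<y_+$, Lemma~\ref{lem:tight} then
shows that the diameters of unexposed clusters are tight. So, for both
measures,
\begin{equation}\label{eq:exposed}
\text{the event ``$C_i$ is exposed'' becomes ``$C_0$ is infinite'' in the limit.}
\end{equation}

\begin{Proposition}\label{prop:limit}
For $1<y<Y(2)$, every averaged limit $\nu$ of $\PP_{2,y}$ satisfies
$\nu\le\phi^1_y$. For almost every such $y$, some averaged limit can be
coupled with $\phi^1_y$ so that the same wall sites lie in infinite
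clusters in both configurations.
\end{Proposition}

\begin{proof}
\emph{Domination.} Let $B=B_\ell(i)$ be far from $\partial\Lambda$.
Condition on the marks outside $B$ and on the edges not incident to $B$.
Call this outer configuration \emph{regular} if all its exposed clusters
adjacent to $B$ are marked.

If it is not regular, one can choose the remaining edges and marks so that
$i$ is the only mark of an exposed cluster. By Lemma~\ref{lem:few}, the
expected number of sites with this property is $o(L)$. By finite energy,
the averaged probability of not being regular tends to $0$.

Suppose now that it is regular. Opening an edge or adding a mark multiplies
$\prod_Cw(C)$ by $1$ or by $1/q$, unless two marked clusters merge. In that
case the factor is
\[
\frac{S(1)\,S(1+\kappa+\kappa')}{S(1+\kappa)\,S(1+\kappa')}
=1-\frac{S(\kappa)S(\kappa')}{S(1+\kappa)\,S(1+\kappa')}\le1 .
\]
The factor is $1/q$ whenever an unmarked cluster contained in $B$ is merged
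with another cluster or receives a mark. By Holley's criterion, the
conditional law is dominated by the wired measure on $B$. Letting
$\ell\to\infty$ gives $\nu\le\phi^1_y$.

\smallskip
\emph{The density of marks.} Let $\mathcal Z(y)$ be the sum of the weights
in~\eqref{eq:P}, for $r=2$. Then
$\mathcal Z(y)/\mathcal Z(1)=\PP_{2,1}[G]$, where $G$ is a product over
the clusters that meet the wall. An unexposed cluster contributes
$1+(y^{m}-1)/q$, and an exposed one contributes between $y^m/K$ and $Ky^m$.
Let $G^1$ be the same product, with exactly $y^m$ for the exposed clusters.
It is increasing, and $\phi^1_{\Lambda,1}[G^1]$ is the corresponding ratio
of wired partition functions.

By Lemma~\ref{lem:top} and~\eqref{eq:surgery}, $\Lambda$ has an open
left--right crossing with $\PP_{2,1}$-probability $e^{-o(L)}$. Condition on
the highest crossing $\Gamma$ and on the edges above it. At most $2T+3$
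exposed clusters have a vertex on or below $\Gamma$. So, up to factors
$K^T$, we may replace $G$ by $G^1$, and the conditional law by
$\phi^1_{\Lambda,1}$ conditioned on all edges on and above $\Gamma$ being
open. The FKG inequality then gives
\[
\log\frac{\mathcal Z(y)}{\mathcal Z(1)}\ge\log\phi^1_{\Lambda,1}[G^1]-o(L).
\]
Take $y=Y(2)$, and write each logarithm as the integral of its derivative.
Since $\phi^1_{\Lambda,z}\ge\phi^1_z$, we obtain
\[
\liminf_{T\to\infty}\int_1^{Y(2)}\frac{\PP_{2,z}[|\eta|]}{L}\,\frac{dz}{z-1}
\ \ge\ \int_1^{Y(2)}\phi^1_z(0\in\eta)\,\frac{dz}{z-1}.
\]
The integrands are uniformly bounded. By the first step,
$\limsup_T\PP_{2,z}[|\eta|]/L\le\phi^1_z(0\in\eta)$. Fatou's lemma shows
that equality holds for almost every $z$. So, for almost every $y$, some
averaged limit satisfies $\nu(0\in\eta)=\phi^1_y(0\in\eta)$.

\smallskip
\emph{The infinite clusters.} Let
\[
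g(C)=\frac{(y-1)\,y^{m(C)-1}}{y^{m(C)}+q-1}\ \text{ if $C$ is finite},
\qquad g(C)=1-\frac1y\ \text{ if $C$ is infinite}.
\]
This function is increasing, and reaches its maximum only at infinite
clusters. Given $\omega$, a wall site of an unexposed cluster $C$ is marked
with probability $g(C)$. A wall site of an exposed cluster is marked with
probability $1-1/y$ under $\phi^1_{\Lambda,y}$. The same is true under
$\PP_{2,y}$, given that the cluster has another mark, and the expected
number of lone marks in exposed clusters is $o(L)$. Hence,
by~\eqref{eq:exposed},
\[
\nu(0\in\eta)\le\nu[g(C_0)]\le\phi^1_y[g(C_0)]=\phi^1_y(0\in\eta).
\]
For the limit found above, these are equalities. In a monotone coupling,
$g(C_i)$ is then the same in both configurations, for every wall site $i$.
\end{proof}

\subsection{An upper bound on the drying point}\label{sec:dry1}

Let $y=Y(r)$ with $2<r<\infty$, and assume that $\theta(y)=0$. If $e_i$ is
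uncovered, then $V_i$ occurs and $\kappa_i=0$. Since $\alpha(3)<1$, the
identity~\eqref{eq:B} implies
\[
\PP_{2,y}(V_i)\ge\alpha(3).
\]
By Proposition~\ref{prop:limit}, averaged limits have no infinite cluster.
So the averaged probability that an exposed cluster meets $B_\ell(i)$ tends
to $0$, for every $\ell$. Conditioning on the exposed clusters and
using~\eqref{eq:U}, we get $\langle\PP_{2,y}(V_i)\rangle\to U(y)=\alpha(r)$.
Thus $r\ge3$. As $\theta$ is non-decreasing,
\[
\theta(y)>0\qquad\text{for all }y>y_- .
\]

\subsection{A lower bound on the drying point}\label{sec:dry2}

Let $y=Y(r)\in(1,Y(2))$ be a value for which the second assertion of
Proposition~\ref{prop:limit} holds. We work along the sequence that defines
$\nu$, and we assume that $\theta(y)>0$.

Let us show that the bottom is sealed for $\PP_{2,y}$. Fix $\eps>0$. By the
coupling and the ergodicity of $\phi^1_y$, there is $j$ such that, with
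$\nu$-probability at least $1-\eps$, both $[-j,0]$ and $[1,j]$ contain a
wall site in an infinite cluster. By finite energy, such a site is
connected to every row.

Fix $R$, and list from left to right the wall sites of $\Lambda$ that are
connected to row $R$. On average, all but $(\eps+o(1))L$ wall edges lie
between two consecutive sites of this list at distance at most $2j$. Such
an edge contributes to $X_{0,R}$ only if the two sites are not connected
within the rows $0,\dots,R$. By planarity, this happens for at most $\Xi_R$
consecutive pairs. Lemma~\ref{lem:few} gives
\[
\limsup_T\frac1L\,\PP_{2,y}[X_{0,R}]\le\eps+\frac{2jK}R ,
\]
so the bottom is sealed.

The top is sealed by Lemma~\ref{lem:top}, and Theorem~\ref{thm:kappa}
applies. Averaging~\eqref{eq:B}, we find that
\[
\langle\PP_{2,y}(V_i)\rangle\to\alpha(3).
\]
If $C_i$ is exposed, then $V_i$ occurs, by planarity. In any case, given
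the exposed clusters, $V_i$ fails with probability at most
$1-U(y)=1-\alpha(r)$. The averaged probability that $C_i$ is exposed tends
to $\theta(y)$, by~\eqref{eq:exposed} and the coupling. Therefore
\begin{equation}\label{eq:dry}
1-\alpha(3)\le\big(1-\alpha(r)\big)\big(1-\theta(y)\big).
\end{equation}
In particular $r<3$.

Thus $\theta$ vanishes at almost every $y<y_-$, and by monotonicity at all
of them. By Section~\ref{sec:dry1}, the inequality~\eqref{eq:dry} holds for
almost every $y\in(y_-,Y(2))$. By monotonicity again, it holds on the whole
of $[y_-,Y(2))$. This is Theorem~\ref{thm:main}(iii), and it includes
$\theta(y_-)=0$.

\subsection{End of the proofs}

We have shown that $\phi^1_y$ has an infinite cluster if and only if
$y>y_-$. For $y\le y_-$, Lemma~\ref{lem:unique} gives $\phi^0_y=\phi^1_y$.
For $y_-<y<y_+$, the measure $\phi^0_y$ has no infinite cluster
(Section~\ref{sec:lower}), so the two measures differ. For $y\ge y_+$ they
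agree by~\eqref{eq:wet}, so $\phi^0_y$ has an infinite cluster. This
completes the proof of Theorem~\ref{thm:main}.

For integer $q$, we use the Edwards--Sokal coupling. The measures
$\mu^{\rm f}_h$ and $\mu^1_h$ are obtained from $\phi^0_y$ and $\phi^1_y$
by giving the colour $1$ to the marked or infinite clusters, and
independent uniform colours to the others. (Under $\phi^0_y$ an infinite
cluster is always marked, since it meets the circuits found in
Lemma~\ref{lem:unique}.) So $\mu^{\rm f}_h=\mu^1_h$ when
$y\notin(y_-,y_+)$.

Given $\omega$, the origin has colour $1$ with probability
$y^{m(C_0)}/(y^{m(C_0)}+q-1)<1$ if $C_0$ is finite, and with probability
$1$ otherwise. This is an increasing function of $\omega$. For
$y_-<y<y_+$, a monotone coupling therefore gives
$\mu^1_h(\sigma_0=1)>\mu^{\rm f}_h(\sigma_0=1)$. Theorem~\ref{thm:potts} is
proved. \qed

\section*{Appendix. Proof of Theorem~\ref{thm:kappa}}

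Write $\PP=\PP_{r,y}$. Since both sides are sealed, the middle of $\Lambda$
can be wired at a small exponential cost. We deduce that most of it is well
connected, and then join it to the wall and to the top row by finite
energy.

Fix $\zeta>0$. Choose $\eps\in(0,\zeta)$ such that
$2\gamma(\eps)<c\zeta/10$, where $\gamma$ is as in~\eqref{eq:surgery}. On
each of the two sides, choose rows $a<R$ such that
$\limsup_T\PP[X_{a,R}]/L\le\eps^2/2$. Since $X_{a,R}$ is non-increasing in
$R$, we may use the same $R$ on both sides. We call the rows
$R+1,\dots,T-R-1$ the \emph{band}.

\begin{Lemma}\label{lem:band}
If $E$ is a decreasing event that depends only on the edges of the band,
then
\[
\PP(E)\le\eps+o(1)+e^{2\gamma(\eps)L}K^T\,\psi^1(E).
\]
\end{Lemma}

\begin{proof}
Let $H$ be the event that there are open left--right crossings both below
and above the band. By Markov's inequality, both variables $X_{a,R}$ are at
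most $\eps L$, except on an event of probability $\eps+o(1)$.
Applying~\eqref{eq:surgery} on each side gives
\[
\PP(E)\le\eps+o(1)+e^{2\gamma(\eps)L}\,\PP(E\cap H).
\]
On $H$, condition on the lowest crossing, on the highest crossing, on the
marks, and on all edges that are not strictly between the two crossings. At
most $2T+4$ clusters have a vertex on or between the crossings and meet the
wall or $\partial\Lambda$. The other clusters in this region have weight
$q$. So the conditional law has density at most $K^T$ with respect to the
critical wired measure on the region. The latter dominates $\psi^1$, and
hence $\PP(E\cap H)\le K^T\psi^1(E)$.
\end{proof}

Divide the columns $0,\dots,L-1$ of the band into $T$ \emph{windows} of $T$
columns, and each window into $\sqrt T$ \emph{slabs} of $\sqrt T$ columns.
We ignore the first and last windows. Any other window forms a
\emph{triple} with its two neighbours. It is \emph{good} if
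\begin{itemize}
\item[(C$_1$)] its triple has an open left--right crossing, and
\item[(C$_2$)] in each of its two neighbours, at least half of the slabs
have an open top--bottom crossing.
\end{itemize}
Otherwise it is \emph{bad}.

\begin{Lemma}\label{lem:windows}
The expected number of bad windows under $\PP$ is at most
$(2\zeta+o(1))T$.
\end{Lemma}

\begin{proof}
Let $E$ be the decreasing event that at least $\zeta T$ windows are bad. We
first bound $\psi^1(E)$. Call a dual cluster \emph{large} if its diameter
is at least $\sqrt T$. Let $\Delta$ be the sum of the diameters of the
large dual clusters that contain a face adjacent to the band.

If (C$_1$) fails, a dual path crosses the triple vertically, and its
diameter is at least $T/2$ for large $T$. If (C$_2$) fails, at least
$\sqrt T/2$ slabs are crossed horizontally by dual paths. Their clusters
are large, and their horizontal projections cover a length at least $T/2$.
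In both cases, the sum of $\min(\diam C,T)$ over the large dual clusters
$C$ that meet the triple is at least $T/2$.

A cluster of diameter $d$ meets at most $d/T+4$ triples, and
$(d/T+4)\min(d,T)\le5d$. Summing over the bad windows, we see that $E$
implies $\Delta\ge\zeta L/10$. The dual of $\psi^1$ is $\psi^0$, so
Lemma~\ref{lem:few} gives
\[
\psi^1(E)\le e^{-c\zeta L/10}\big(1+Ke^{-c\sqrt T}\big)^{2LT}
=e^{-c\zeta L/10+o(L)} .
\]
By Lemma~\ref{lem:band} and our choice of $\eps$, we get
$\PP(E)\le\zeta+o(1)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:kappa}}]
Condition on the edges of the band, and consider a good window. The
crossing in (C$_1$) meets all the crossings in (C$_2$). So they belong to
one cluster $C$. In each of the two neighbouring windows, $C$ has at least
$\sqrt T/2$ vertices on the bottom row of the band, and at least
$\sqrt T/2$ on its top row.

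By finite energy, the marks and the edges outside the band dominate
independent Bernoulli variables with some parameter $p>0$ that does not
depend on $T$. Consider one of these vertices on the bottom row of the
band. For the Bernoulli variables, the vertical segment joining it to the
wall is open and ends at a mark with probability $p^{R+2}$. Likewise, a
vertex on the top row of the band is joined vertically to row $T$ with
probability $p^{R+1}$. These events are independent for distinct vertices,
and $R$ is fixed.

Hence, with conditional probability tending to $1$ uniformly, $C$ has a
mark below each of the two neighbouring windows, and at least $2k$ vertices
in row $T$. In that case $\kappa_i\ge k$ for every wall site $i$ below the
good window. By Lemma~\ref{lem:windows},
\[
\liminf_T\,\langle\PP(\kappa_i\ge k)\rangle\ge1-2\zeta .
\]
Since $\zeta$ is arbitrary, the theorem follows.
\end{proof}

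\end{document}
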